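\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\kk{\Bbbk}
\def\calA{\mathcal A}
\def\calB{\mathcal B}
\def\calE{\mathcal E}
\def\calI{\mathcal I}
\def\GL{\mathrm{GL}}
\def\Diff{\mathrm{Diff}}
\def\Hom{\mathrm{Hom}}
\def\Ind{\operatorname{Ind}}
\def\Fr{\mathrm{Fr}}
\def\rk{\mathrm{rk}}
\def\sr{\mathrm{sr}}
\def\usr{\mathrm{usr}}
\def\eps{\varepsilon}

\begin{document}

\title[Slope one stability away from two]{Slope one homological stability away from two for modules, quadratic modules and manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

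\begin{abstract}
We show that, once $2$ is inverted in the coefficients, homological stability holds with slope~$1$ in three settings: general linear groups of arbitrary modules over a ring of finite stable rank, unitary groups of arbitrary quadratic modules over a ring of finite unitary stable rank, and moduli spaces of manifolds of dimension $2n\geq 6$ for which the group ring of the fundamental group has finite unitary stable rank. This doubles the slope in Friedrich's theorems and proves a conjecture of Sierra. On the way we double the known connectivity of the complex of isotropic unimodular sequences.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

A sequence of spaces $X_1\to X_2\to\cdots$ is homologically stable with \emph{slope}~$A$ if $H_k(X_g)\to H_k(X_{g+1})$ is an isomorphism for $k\leq Ag+B$, where $B$ is a constant. The slope measures how much of the homology of $X_g$ is given by a calculation in the limit. Friedrich~\cite{Fri} established slope $\frac12$ with integral coefficients for three very general families. We prove that all three have slope~$1$ with coefficients in
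\[\kk:=\Z[\tfrac12],\]
and hence rationally and at every odd prime. We obtain nothing new at the prime~$2$, and we do not treat the variants in \cite{Fri} for commutator subgroups and tangential structures.

\subsection{General Linear Groups}

Let $R$ be a non-zero ring of finite stable rank $\sr(R)$. For a right $R$-module $M$ let $\rk(M)$ be the supremum of those $g$ for which $R^g$ is a direct summand of~$M$.

\begin{thma}
The map
\[H_k(\GL(M);\kk)\longrightarrow H_k(\GL(M\oplus R);\kk)\]
is an epimorphism for $k\leq\rk(M)-\sr(R)+1$ and an isomorphism for $k\leq\rk(M)-\sr(R)$.
\end{thma}

In this generality the known slope was $\frac12$, by van der Kallen~\cite{vdK} for free modules and by Friedrich for all modules. Slope~$1$ over $\kk$ was proved for $\Z$ and the Gaussian and Eisenstein integers by Kupers--Miller--Patzt~\cite{KMP}. The closest earlier result is due to Bernard--Miller--Sroka~\cite{BMS}. They prove slope~$1$ for $\GL_g(R)$ when stably free $R$-modules are free and all complexes of partial bases are Cohen--Macaulay. Theorem~A needs neither assumption, so it covers for instance all Dedekind domains and all finitely generated commutative rings. For rings of stable rank~$1$ the two ranges agree, while for the rings of stable rank~$2$ in their class their range is one degree larger.

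For an infinite field $F$ we have $H_g(\GL_g(F),\GL_{g-1}(F))\cong K^M_g(F)$ by~\cite{NS}, so the range in Theorem~A is best possible in general. It is also necessary to invert~$2$: Wang~\cite{Wang} has shown that the mod~$2$ homology of $\GL_g(\Z)$ is not stable with any slope above~$\frac23$. A version with polynomial coefficients is given in Theorem~\ref{ThmGL}.

\subsection{Unitary Groups}

For a quadratic module $M$, possibly singular, let $U(M)$ be its group of isometries. Its Witt index $g(M)$ is the supremum of those $g$ for which the hyperbolic module $H^g$ is a summand of~$M$. We write $\usr(R)$ for the unitary stable rank.

\begin{thmb}
The map
\[H_k(U(M);\kk)\longrightarrow H_k(U(M\oplus H);\kk)\]
is an epimorphism for $k\leq g(M)-\usr(R)$ and an isomorphism for $k\leq g(M)-\usr(R)-1$.
\end{thmb}

Mirzaii--van der Kallen~\cite{MvdK} and Friedrich obtained slope~$\frac12$, and Sierra--Wahl~\cite{SW} obtained slope~$\frac23$ for symplectic groups, all with integral coefficients. Slopes of at least~$1$ were known for special rings, such as fields other than $\mathbb F_2$ by Sprehn--Wahl~\cite{SpW}. The version with polynomial coefficients is Theorem~\ref{ThmU}.

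There are two ingredients. The first, shared with Theorem~A, is an induction over all polynomial coefficient systems at once. The unipotent part of a stabiliser is absorbed into the coefficients, and a parity argument shows that degree~$r$ costs only $\lfloor r/2\rfloor$ in the range. The second is Theorem~\ref{ThmIU}, which says that the complex of isotropic unimodular sequences is $(g(M)-\usr(R)-2)$-connected. This is twice the bound in \cite{MvdK,Fri}, and it does not involve inverting~$2$.

\subsection{Moduli Spaces of Manifolds}

Let $W_{g,1}$ be the complement of an open disc in $\#^g(S^n\times S^n)$. The genus $g(W)$ of a compact connected smooth $2n$-manifold $W$ is the largest $g$ for which $W_{g,1}$ embeds in~$W$. We stabilise by the boundary connected sum with $W_{1,1}$, extending diffeomorphisms by the identity. This is equivalent to the stabilisation map in~\cite{Fri}.

\begin{thmc}
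Let $W$ be a compact connected manifold of dimension $2n\geq6$ with non-empty boundary, and let $u=\usr(\Z[\pi_1(W)])$. Then
\[H_k(B\Diff_\partial(W);\kk)\longrightarrow H_k(B\Diff_\partial(W\natural W_{1,1});\kk)\]
is an epimorphism for $k\leq g(W)-u-1$ and an isomorphism for $k\leq g(W)-u-2$.
\end{thmc}

By the bounds on $\usr$ collected in \cite[Sec.~3.1]{Fri}, we get an isomorphism for $k\leq g(W)-4$ if $W$ is simply-connected, and for $k\leq g(W)-h-5$ if $\pi_1(W)$ is virtually polycyclic of Hirsch length~$h$.

Slope $\frac12$ is due to Galatius--Randal-Williams~\cite{GRW} in the simply-connected case and to Friedrich in general. For $W_{g,1}$ with $n$ odd, Sierra~\cite{Sie} proved slope $\frac23$ over $\kk$ (over $\Z$ if $n=3,7$) and slope $\frac{3n-6}{3n-5}$ over $\mathbb Q$. The rational result led him to conjecture a slope of at least~$1$. Theorem~C proves this conjecture for rational coefficients, and indeed over $\kk$, for both parities of~$n$.

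\section{Homological Stability for General Linear Groups}\label{SecGL}

This section contains the inductive argument in its simplest form. We write $s=\sr(R)$ and recall that $\sr(R^{\mathrm{op}})=s$ by~\cite{Vas}. A space is $(-1)$-connected if it is non-empty, and lower connectivity is no condition.

\subsection{The Complex and its Connectivity}

We use two known results.

\begin{lem}[{\cite[Prop.~2.5]{GRW}}]\label{LemFull}
Let $Y$ be a $d$-connected full subcomplex of a simplicial complex~$X$. Suppose that $Y\cap\mathrm{Link}(\alpha)$ is $(d-q)$-connected for every simplex $\alpha$ with $q$ vertices, none of them in~$Y$. Then $X$ is $d$-connected.
\end{lem}

\begin{thm}[{\cite[Thm.~2.6]{vdK}}]\label{ThmvdK}
Let $m<t$ and $\delta\in\{0,1\}$, and let $\alpha$ be a unimodular sequence of length $q\geq0$ in $R^t$. The poset of non-empty sequences $x$ in $R^m+\delta e_{m+1}$ with $(\alpha,x)$ unimodular is $(m-s-q-1)$-connected.
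\end{thm}

The corresponding simplicial complex of unordered sets is a retract of the realisation of this poset, so it is at least as highly connected.

Let $V$ be a module and $\Phi\subseteq\Hom(V,R)$ a left submodule. We call $(v_1,\dots,v_p)$ \emph{$\Phi$-unimodular} if there are $\phi_i\in\Phi$ with $\phi_i(v_j)=\delta_{ij}$.

\begin{lem}\label{LemPhi}
Let $(e_1,\dots,e_{m+\delta})$ and $\alpha$ be $\Phi$-unimodular, with $\alpha$ of length $q\geq0$. The complex of finite subsets $x$ of $\langle e_1,\dots,e_m\rangle+\delta e_{m+1}$ with $(\alpha,x)$ $\Phi$-unimodular is $(m-s-q-1)$-connected.
\end{lem}

\begin{proof}
Take a list of $t>m$ elements of $\Phi$ which begins with functionals dual to the $e_i$ and contains functionals dual to~$\alpha$. The resulting map $\phi\colon V\to R^t$ sends the $e_i$ to part of a basis. So Theorem~\ref{ThmvdK} applies to the subcomplex of those $x$ for which $\phi(\alpha,x)$ is unimodular. Our complex is the directed union of these subcomplexes.
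\end{proof}

Let $K(M)$ be the complex whose simplices are the sets of functionals $\{\phi_1,\dots,\phi_p\}$ for which $(\phi_i)\colon M\to R^p$ is surjective.

\begin{prop}\label{PropK}
Let $\rk(M)\geq g$. Then $K(M)$ is $(g-s-1)$-connected, and $\GL(M)$ acts transitively on the ordered simplices with $p\leq g-s$ vertices.
\end{prop}

\begin{proof}
For connectivity apply Lemmas~\ref{LemPhi} and~\ref{LemFull} to the $R^{\mathrm{op}}$-module $\Hom(M,R)$, with $\Phi$ the evaluations and $\delta=0$. An ordered simplex is the projection of a decomposition $M=N\oplus R^p$. Transitivity therefore follows from cancellation: $N\oplus R\cong N'\oplus R$ and $\rk(N)\geq s$ imply $N\cong N'$ \cite[Prop.~2.7]{Fri}.
\end{proof}

The stabiliser of the standard ordered simplex of $K(N\oplus R^p)$ is
\[P(N)=N^p\rtimes\GL(N),\qquad N^p=\Hom(R^p,N).\]

\subsection{Homological Stability}

A functor $F$ from $R$-modules to $\kk$-modules has \emph{degree $\leq r$} if its $(r+1)$-st cross effect vanishes~\cite{EM}. Degree $\leq-1$ means $F=0$. We recall the standard properties of such functors. They are closed under subquotients and extensions. The $r$-th cross effect is additive in each variable. The function $\phi\mapsto F(\phi)$ has vanishing $(r+1)$-st differences. The functor $N\mapsto F(N\oplus Y)/F(N)$ has degree $\leq r-1$. The diagonal of a bifunctor of degrees $\leq a$ and $\leq b$ in its two variables has degree $\leq a+b$.

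We write $D_*(M;F)$ for the homology of the mapping cone of
\[C_*(\GL(M);F(M))\longrightarrow C_*(\GL(M\oplus R);F(M\oplus R)),\]
also when $F$ takes values in chain complexes. The case $F=\kk$ of the following theorem is Theorem~A.

\begin{thm}\label{ThmGL}
If $F$ has degree $\leq r$, where $r\geq0$, then $D_d(M;F)=0$ for $d\leq\rk(M)-s+1-\lfloor r/2\rfloor$.
\end{thm}

The proof uses three lemmas. The first rests on the classical fact that the centre of a group acts trivially on its homology.

\begin{lem}\label{LemParity}
A functor $F$ of degree $\leq r$ has a summand $F^+$ of degree $\leq2\lfloor r/2\rfloor$ with $D_*(M;F)=D_*(M;F^+)$.
\end{lem}

\begin{proof}
Split $F=F^+\oplus F^-$ using the natural involution $F(-1)$. As $-1$ is central in $\GL(M)$, the homology with coefficients in $F^-$ vanishes. On the $r$-th cross effect of $F^+$ the involution acts both as~$1$ and, by additivity, as $(-1)^r$. So this cross effect is zero if $r$ is odd.
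\end{proof}

We say that a chain complex depending naturally on $N$ is \emph{built from} certain complexes if, in each finite range of degrees, it is obtained from them by finitely many natural extensions and quasi-isomorphisms. We write $A[i]$ for $A$ placed in degree~$i$.

\begin{lem}\label{LemPieces}
Let $F$ have degree $\leq r$. The cone $Q(N)$ of
\[F(N)\longrightarrow C_*(N^p;F(N\oplus R^p))\]
is built from complexes $A[i]$, where the functor $A$ has degree $\leq r-1$ if $i=0$ and degree $\leq r+i$ if $i\geq1$.
\end{lem}

\begin{proof}
Put $B(N)=F(N\oplus R^p)$. Then $Q$ is built from $B/F$, which has degree $\leq r-1$, and from $C_*(N^p;B)/B$. A product $\prod_{i=0}^r(u_i-1)$ with $u_i\in N^p$ acts on $B$ as an $(r+1)$-st difference of $F$, hence as zero. So the powers of the augmentation ideal give a finite filtration of $B$ by subfunctors, whose quotients $B'$ have degree $\leq r$ and trivial $N^p$-action.

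The homology of $C_*(N^p;B')/B'$ consists of the groups $H_i(N^p;B'(N))$ with $i\geq1$. For fixed trivial coefficients, $H_i(N^p;-)$ has degree $\leq i$ in~$N$, because a smash product of $i+1$ connected spaces is $i$-connected. Hence $H_i(N^p;B'(N))$ has degree $\leq r+i$.
\end{proof}

The last lemma is a standard device in relative stability arguments, compare~\cite{RWW}.

\begin{lem}\label{LemSwap}
The inclusion $N\to N\oplus R$ induces the zero map $D_d(N;F)\to D_d(N\oplus R;F)$.
\end{lem}

\begin{proof}
Write $R_a$ for the summand in the statement and $R_b$ for the one used to define~$D_*$. Let $\tau$ interchange them. A class is represented by a chain $x$ for $N\oplus R_b$ whose boundary $y$ is a cycle for~$N$. The standard chain homotopy $h$ for conjugation gives $\tau x-x=\partial hx+hy$. The chain $\tau x$ comes from $N\oplus R_a$. Since $\tau$ centralises $\GL(N)$ and fixes $F(N)$, the chain $hy$ is, up to sign, the shuffle product of $y$ with the $1$-cycle~$[\tau]$. This is a boundary because $H_1(\langle\tau\rangle;\kk)=0$.
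\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmGL}]
By Lemma~\ref{LemParity} we may take $r=2m$. We show by induction on $g$, for all $F$ at once, that $D_d(M;F)=0$ if $\rk(M)\geq g$ and $0\leq d\leq g-s+1-m$.

\emph{Step 1: The spectral sequence.} Let $C_p(M)$ be the oriented chains of $K(M)$ on simplices with $p$ vertices, with $C_0(M)=\Z$. By Proposition~\ref{PropK}, the total complex of $C_*(\GL(M);C_\bullet(M)\otimes F(M))$ has no homology in degrees $\leq g-s$. Form the cone of its map to the same complex for $M\oplus R$, and filter by~$p$. This gives a spectral sequence $E^1_{p,q}$ with $E^1_{0,d}=D_d(M;F)$ which converges to zero in total degrees $\leq g-s+1$. It suffices to show that no non-zero differential hits $E_{0,d}$. So let $p\geq1$ and $q=d+1-p\geq0$.

\emph{Step 2: Low degrees.} Let $m=0$, so that $F$ is constant. A transposition reverses the orientation of a simplex, so
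\begin{equation}\label{EqH0}
H_0(\GL(M');C_p(M')\otimes F)=0\quad\text{for all $M'$ and all $p\geq2$.}
\end{equation}
The case $d=0$ is trivial. If $d=1$ then $g\geq s$. The spectral sequence for $M\oplus R$ alone and \eqref{EqH0} then show that $H_1(M\rtimes\GL(M);F)$ surjects onto $H_1(\GL(M\oplus R);F)$. The element $-1$ kills the contribution of~$M$, so $D_1(M;F)=0$. From now on we assume $d\geq2$ if $m=0$.

\emph{Step 3: The standard simplex.} If $m=q=0$ then $E^1_{p,q}=0$ by~\eqref{EqH0}. Otherwise $p\leq g-s+1$, and we write $M=N\oplus R^p$ with $\rk(N)\geq g-p$. Let $Y_*$ be the homology of the cone of
\[C_*(P(N);F(M))\longrightarrow C_*(P(N\oplus R);F(M\oplus R)).\]
Define $\overline Y_*$ in the same way, using the groups $P(-)\rtimes\Sigma_p$ and twisting by the sign. Shapiro's lemma gives a map $\overline Y_q\to E^1_{p,q}$, which we claim is surjective.

For $p\leq g-s$ it is bijective, since both groups act transitively. For $p=g-s+1$ the group $\GL(M\oplus R)$ still acts transitively, and either $q=0$, or $q=1$, $m=0$ and $p\geq2$. In both cases $E^1_{p,q}$ is a quotient of the corresponding absolute group for $M\oplus R$, in the second case by~\eqref{EqH0}. This proves the claim.

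\emph{Step 4: Removing the unipotent part.} There is a long exact sequence
\[\cdots\longrightarrow D_j(N;F)\longrightarrow Y_j\longrightarrow D_j(N;Q)\longrightarrow\cdots.\]
Each non-zero piece $A[i]$ in Lemma~\ref{LemPieces} satisfies $\lfloor\deg(A)/2\rfloor\leq m+i-1$. By induction $D_j(N;Q)=0$ for $j\leq g-p-s+2-m$, and in particular for $j\leq q$. Also $D_j(N;F)=0$ for $j<q$. Hence $Y_j=0$ for $j<q$, and $D_q(N;F)\to Y_q$ is surjective.

It follows that $\overline Y_q=(Y_q\otimes\mathrm{sgn})_{\Sigma_p}$. Moreover $\Sigma_p$ acts trivially on $Y_q$, because it centralises $\GL(N\oplus R)$ and fixes $F(N\oplus R)$. So $E^1_{p,q}=0$ for $p\geq2$. For $p=1$ the image of $d^1$ is the image of $D_d(N;F)\to D_d(M;F)$, which is zero by Lemma~\ref{LemSwap}.
\end{proof}

\section{Homological Stability for Unitary Groups}\label{SecU}

To repeat the argument of Section~\ref{SecGL} we need a complex whose connectivity grows with slope~$1$ and whose stabilisers are unitary groups extended by nilpotent groups. Most of this section is spent on showing that the complex of isotropic sequences has the required connectivity.

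\subsection{The Complex and its Connectivity}

We use $(\eps,\Lambda)$-quadratic modules $(M,\lambda,\mu)$ as in \cite[Sec.~3.1]{Fri}. Thus $\lambda$ is antilinear in the first variable and linear in the second, $\mu$ takes values in $R/\Lambda$, and
\begin{gather*}
\lambda(x,y)=\eps\overline{\lambda(y,x)},\qquad \mu(xa)=\overline a\mu(x)a,\\
\mu(x+y)-\mu(x)-\mu(y)\equiv\lambda(x,y),\qquad\lambda(x,x)=\mu(x)+\eps\overline{\mu(x)}.
\end{gather*}
The last axiom is standard. It is implicit in \cite{Fri}, where it is needed for transvections to be isometries. Let $u=\usr(R)$. Besides $u\geq s\geq1$ we use the following facts \cite[Cor.~3.13, Cor.~3.14]{Fri}.
\begin{itemize}
\item[(T)] If $g(M)\geq u+1$, then $U(M)$ acts transitively on the $\lambda$-unimodular vectors with a given value of~$\mu$.
\item[(C)] If $M\oplus H\cong M'\oplus H$ and $g(M)\geq u$, then $M\cong M'$.
\end{itemize}
Here a sequence $\sigma=(v_1,\dots,v_p)$ is \emph{$\lambda$-unimodular} if there are $w_i\in M$ with $\lambda(w_i,v_j)=\delta_{ij}$. It is \emph{isotropic} if $\lambda$ and $\mu$ vanish on its span.

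Let $I(M)$ be the simplicial complex of isotropic $\lambda$-unimodular sets. If $\sigma$ is $\lambda$-unimodular, a sequence $x$ in $\sigma^\perp$ is $\lambda$-unimodular in $\sigma^\perp$ exactly when $(\sigma,x)$ is $\lambda$-unimodular in~$M$. In particular, the link of a simplex $x$ of $I(M)$ is $I(x^\perp)$.

\begin{thm}\label{ThmIU}
The complex $I(M)$ is $(g(M)-u-2)$-connected, and the link of a simplex with $p$ vertices is $(g(M)-u-p-2)$-connected.
\end{thm}

Thus $I(M)$ is weakly Cohen--Macaulay of dimension $g(M)-u-1$. By \cite[Prop.~2.14]{RWW}, the ordered version of a weakly Cohen--Macaulay complex of dimension $j$ is $(j-1)$-connected. So the same bounds hold for the posets of \cite[Thm.~3.23]{Fri}. For symplectic lattices a sharp result of this kind is due to van der Kallen--Looijenga~\cite{vdKL}.

\begin{defn}
A \emph{dual} of $\sigma=(v_1,\dots,v_p)$ is an isotropic sequence $\omega=(w_1,\dots,w_p)$ with $\lambda(w_i,v_j)=\delta_{ij}$. We then call $\langle\sigma,\omega\rangle^\perp$ a \emph{complement} of~$\sigma$.
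\end{defn}

The sequence $\sigma$ need not be isotropic. It can be made so by adding combinations of the $w_i$ to the $v_j$. Hence $(\sigma,\omega)$ is a basis of a copy of $H^p$, which splits off orthogonally.

The theorem will be deduced from the next proposition. Homology has integer coefficients here, and $\widetilde H_{-1}(\emptyset)=\Z$.

\begin{prop}\label{PropGen}
Let $\sigma$ be $\lambda$-unimodular of length $p$, and let $k\leq g(M)-p-u-1$. Then $\widetilde H_k(I(\sigma^\perp))$ is generated by the images of the groups $\widetilde H_k(I(N))$, where $N$ runs over the complements of~$\sigma$.
\end{prop}

\subsection{Proof of Proposition~\ref{PropGen}}

Throughout, $g$ is an integer with $g\leq g(M)$. We first construct duals. The stable range condition is used in a similar way in \cite{Fri,SW}.

\begin{lem}\label{LemDual}
If $g\geq p+u$, then every $\lambda$-unimodular sequence $\sigma$ of length $p$ has a dual, and all its complements have Witt index at least $g-p$.
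\end{lem}

\begin{proof}
The second claim follows from (C). For the first we use induction on~$p$. Choose a dual $\omega'$ of $\sigma'=(v_1,\dots,v_{p-1})$. Its complement contains a copy of $H^{u+1}$, with hyperbolic basis $e_i,f_i$. The functional $\ell=\lambda(v_p,-)$ is surjective on $\sigma'^\perp$. So there is a vector $z$, orthogonal to $\sigma'$ and $H^{u+1}$, with
\[1=\sum\ell(f_i)b_i+c,\qquad c=\ell(z)+\sum\ell(e_i)a_i\]
for some $a_i,b_i\in R$. The stable range condition gives $t_i\in R$ such that the elements $\ell(f_i)+ct_i$ generate $R$ as a right ideal. Hence $\ell$ is surjective on the span $H'$ of the vectors $e_i$ and $f_i+zt_i$.

The module $H'$ is orthogonal to $\sigma'$. It is isomorphic to $H^{u+1}$, since $(e_i)$ is a dual of $(f_i+zt_i)$. The projection of $v_p$ to $H'$ is $\lambda$-unimodular, so by (T) it has the form $e+fr$ for a hyperbolic pair $e,f$ in~$H'$. Thus there is an isotropic $w_p\in H'$ with $\lambda(w_p,v_p)=1$.

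As $\omega'$ is orthogonal to the $e_i$, its projection to $H'$ lies in the span of the~$e_i$. Its projection $\omega''$ to $H'^\perp$ is therefore again a dual of~$\sigma'$. Now $(\omega'',w_p)$ is isotropic and pairs with $\sigma$ by a unitriangular matrix. A change of basis turns it into a dual of~$\sigma$.
\end{proof}

For $\delta\in\{0,1\}$, with $p\geq\delta$, let $\calA^\delta(\sigma)$ be the complex of sets $\alpha$ such that $(\sigma,\alpha)$ is $\lambda$-unimodular and every $a\in\alpha$ satisfies
\[\mu(a)=0,\qquad(\lambda(a,v_1),\dots,\lambda(a,v_p))=(\delta,0,\dots,0).\]
The members of $\alpha$ need not be orthogonal. Following \cite{Sie,SW} we call the vertices of $\calA^1(\sigma)$ \emph{arcs}.

\begin{lem}\label{LemArcs}
The complex $\calA^\delta(\sigma)$ is $(g-p-u-1)$-connected.
\end{lem}

\begin{proof}
We may assume $g\geq p+u$. Choose a dual $\omega$ and a copy of $H^{g-p}$ in its complement. Let $Y$ be the full subcomplex on $\langle e_1,\dots,e_{g-p}\rangle+\delta w_1\subseteq\omega^\perp$. Given a simplex $\alpha$ with $q\geq0$ vertices, subtract combinations of the $v_j$ from its members to get a sequence $\alpha'$ in~$\omega^\perp$. For $x$ in $\omega^\perp$, the sequence $(\sigma,\alpha,x)$ is $\lambda$-unimodular exactly when $(\alpha',x)$ is. By Lemma~\ref{LemPhi} with $\Phi=\lambda(M,-)$, the complex $Y\cap\mathrm{Link}(\alpha)$ is $(g-p-s-q-1)$-connected. Now apply Lemma~\ref{LemFull}.
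\end{proof}

We use the following form of the bad simplex argument. Suppose that each simplex $\rho$ of a complex $L$ has a possibly empty face $b(\rho)$, its \emph{bad part}. Assume that $b$ is monotone and that $b(\rho')=b(\rho)$ whenever $b(\rho)\subseteq\rho'\subseteq\rho$. Let $L_q$ consist of the simplices with $|b(\rho)|\leq q$. For $\alpha=b(\alpha)$ let $G_\alpha$ consist of those $x$ in the link of $\alpha$ with $b(\alpha\cup x)=\alpha$. Then $L_q$ arises from $L_{q-1}$ by attaching $\alpha*G_\alpha$ along $\partial\alpha*G_\alpha$ for each such $\alpha$ with $q$ vertices. This gives an exact sequence
\begin{equation}\label{EqBad}
\bigoplus_\alpha\widetilde H_{k+1-q}(G_\alpha)\xrightarrow{y\mapsto\partial\alpha*y}\widetilde H_k(L_{q-1})\to\widetilde H_k(L_q)\to\bigoplus_\alpha\widetilde H_{k-q}(G_\alpha).
\end{equation}
The usual argument requires the groups on the left to vanish. We will show instead that the map out of them is zero.

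\begin{proof}[Proof of Proposition~\ref{PropGen}]
We prove the statement for $k\leq g-p-u-1$ by induction on~$g$. We may assume $p\geq1$ and $k\geq-1$, so that $g\geq u+1$.

Let $\calB$ be the complex of sets $\alpha\cup x$, where $\alpha$ is a simplex of $\calA^1(\sigma)$, $x$ is a simplex of $I((\sigma,\alpha)^\perp)$, and one of them may be empty. First take $x$ as the bad part. Then $L_0=\calA^1(\sigma)$ and $G_x=\calA^1(\sigma,x)$, so Lemma~\ref{LemArcs} and \eqref{EqBad} give $\widetilde H_k(\calB)=0$.

From now on take $\alpha$ as the bad part. Then $\calB_0=I(\sigma^\perp)$ and $G_\alpha=I((\sigma,\alpha)^\perp)$. For $\alpha=(a_1,\dots,a_q)$ the plane $\langle v_1,a_1\rangle$ is hyperbolic, and its orthogonal complement $M_1$ has Witt index at least $g-1$. The projection $\rho$ of $(v_2,\dots,v_p,a_2,\dots,a_q)$ to $M_1$ is $\lambda$-unimodular, and its orthogonal complement in $M_1$ is $(\sigma,\alpha)^\perp$. Since
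\[k+1-q\leq(g-1)-(p+q-2)-u-1,\]
the induction hypothesis gives the following.
\begin{itemize}
\item[$(*)$] The group $\widetilde H_{k+1-q}(G_\alpha)$ is generated by cycles in the complexes $I(N)$, for $N$ a complement of $\rho$ in~$M_1$.
\end{itemize}

\emph{Claim.} If $q\geq2$ and $y$ is a $(k+1-q)$-cycle in $G_\alpha$, then $\partial\alpha*y$ is a boundary in~$\calB_{q-1}$.

We use induction on the number of members of $\alpha$ which are not orthogonal to all the others. If there are none, then $\langle\alpha\rangle$ is isotropic. The vectors $c_i=a_i-a_1$ for $i\geq2$ are vertices of $\calB_0$. Consider the sphere
\[\partial\{a_1,a_2,c_2\}*\partial\{a_3,c_3\}*\cdots*\partial\{a_q,c_q\}.\]
Each of its facets is a basis of $\langle\alpha\rangle$, so its join with $G_\alpha$ lies in~$\calB$. The only facet with $q$ arcs is~$\alpha$. The remaining facets, joined with $y$, give the required chain in~$\calB_{q-1}$.

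Otherwise, order $\alpha$ so that $a_1$ is not orthogonal to all the others. By $(*)$ we may assume that $y$ lies in $I(N)$, where $N$ is the complement given by a dual $(w_2,\dots,w_p,x_2,\dots,x_q)$ of $\rho$ in~$M_1$. The $x_i$ are orthogonal to $\sigma$ and satisfy $\lambda(x_i,a_j)=\delta_{ij}$ for all $1\leq j\leq q$. Put
\[a_1'=a_1-\sum_{i\geq2}x_i\,\overline{\lambda(a_1,a_i)}.\]
This is an arc different from $a_1$, and it is orthogonal to $a_i$ and $x_i$ for all $i\geq2$. The sequence $(\sigma,\alpha,x_2,\dots,x_q)$ is part of a basis of the hyperbolic module split off by~$N$. The same holds with $\alpha'=(a_1',a_2,\dots,a_q)$ in place of~$\alpha$. Therefore the join of $I(N)$ with the sphere
\[\partial\{a_1,a_1'\}*\partial\{a_2,x_2\}*\cdots*\partial\{a_q,x_q\}\]
lies in~$\calB$. The only facets of this sphere with $q$ arcs are $\alpha$ and~$\alpha'$. So $\partial\alpha*y$ is homologous to $\partial\alpha'*y$ in $\calB_{q-1}$, and the latter is a boundary by induction. This proves the claim.

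By the claim and \eqref{EqBad}, the group $\widetilde H_k(\calB_1)$ injects into $\widetilde H_k(\calB)=0$. So $\widetilde H_k(\calB_0)$ is generated by the images of $\widetilde H_k(G_{a})$ for single arcs~$a$. Apply $(*)$ with $q=1$. If $\omega$ is a dual of $\rho$ in $M_1$, then $(a,\omega)$ is a dual of $\sigma$ with the same complement. This finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmIU}}

By Lemma~\ref{LemDual} the statement about links follows from the statement about $I(M)$. The complex $L=\calA^0(\emptyset)$ is $(g-u-1)$-connected. Let the bad part of a simplex consist of those vertices which are not orthogonal to all the others. Then $L_0=L_1=I(M)$ and $G_\sigma=I(\sigma^\perp)$.

Let $k\leq g-u-2$ and let $\sigma$ be bad with $p$ vertices. By Proposition~\ref{PropGen}, the group $\widetilde H_{k+1-p}(G_\sigma)$ is generated by cycles $y$ in $I(\langle\sigma,\omega\rangle^\perp)$ for duals~$\omega$. The join of such a $y$ with the sphere
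\[\partial\{v_1,w_1\}*\cdots*\partial\{v_p,w_p\}\]
is a cycle in~$L$. It is the sum of $\pm\sigma*y$ and a chain in $L_{p-1}$, since a vertex $w_i$ is orthogonal to every other vertex of a simplex in this join. So the first map in \eqref{EqBad} vanishes for every~$p$. Hence $\widetilde H_k(I(M))$ injects into $\widetilde H_k(L)=0$.

By the Hurewicz theorem it remains to show that $I(M)$ is simply-connected if $g\geq u+3$. For $p\leq3$ the complex $G_\sigma$ is non-empty by Lemma~\ref{LemDual}. So $\partial\sigma*G_\sigma$ is simply-connected for all $p\geq3$, and $\pi_1(L_2)=\pi_1(L)=0$.

For $p=2$ consider the paths $(v_1,x,v_2)$, where $x$ is a vertex of~$G_\sigma$. Two of them are homotopic in $I(M)$ if their middle vertices lie in the same component of~$G_\sigma$. They are also homotopic if these vertices lie in the same complement of $\sigma$, as both are then homotopic to $(v_1,w_2,w_1,v_2)$. By Proposition~\ref{PropGen} in degree~$0$, all these paths are homotopic. So $\partial\sigma*G_\sigma\to I(M)$ is trivial on fundamental groups, and $\pi_1(I(M))=\pi_1(L_2)=0$.\qed

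\subsection{Homological Stability}

Let $F$ be a functor from $R$-modules to $\kk$-modules. For a quadratic module $M$ we now define $D_*(M;F)$ using $U(M)\to U(M\oplus H)$. The following theorem contains Theorem~B.

\begin{thm}\label{ThmU}
If $F$ has degree $\leq r$, where $r\geq0$, then $D_d(M;F)=0$ for $d\leq g(M)-u-\lfloor r/2\rfloor$.
\end{thm}

Write $H^p=E\oplus E'$, where $E$ is spanned by the $e_i$ and $E'$ by the~$f_i$. The stabiliser $P(N)$ of $(e_1,\dots,e_p)$ in $U(N\oplus H^p)$ acts on $E^\perp/E=N$, so $P(N)=V(N)\rtimes U(N)$. Recording the $N$-components of the images of the $f_i$ gives a central extension
\[1\longrightarrow Z\longrightarrow V(N)\longrightarrow N^p\longrightarrow1,\]
in which $Z\subseteq U(H^p)$ does not depend on~$N$.

\begin{lem}\label{LemPiecesU}
The conclusion of Lemma~\ref{LemPieces} holds for the cone of
\[F(N)\longrightarrow C_*(V(N);F(N\oplus H^p)),\]
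naturally with respect to isometries and stabilisation of~$N$. The functors $A$ depend only on the underlying module.
\end{lem}

\begin{proof}
Put $X=N\oplus E'$ and $B^0=F(E\oplus X)$. For $j\geq1$ let $\mathrm{cr}_j\subseteq F(E^j\oplus X)$ be the common kernel of the $j$ maps which forget one copy of~$E$. Let $B^j\subseteq B^0$ be its image under the sum map $E^j\to E$. This is a decreasing filtration by functors of $X$, with $B^{r+1}=0$.

For $\psi\colon X\to E$ we claim that $F(1+\psi)-1$ maps $B^j$ into $B^{j+1}$. Let $\tilde\psi$ be $\psi$ followed by the inclusion of the last summand of $E^{j+1}$. Then $F(1+\tilde\psi)-1$ takes $\mathrm{cr}_j$, placed in the first $j$ summands, into $\mathrm{cr}_{j+1}$, where $\mathrm{cr}_0=B^0$. Applying the sum map proves the claim.

So $V(N)$ acts on $B^j/B^{j+1}$ through the action of $N^p=\Hom(E',N)$ on~$X$. Refine the filtration by powers of the augmentation ideal as in Lemma~\ref{LemPieces}. Its quotients $B'$ are then functors of the module $N$ of degree $\leq r$, with trivial $V(N)$-action. The Lyndon--Hochschild--Serre filtration shows that $C_*(V(N);B')/B'$ is built from the complexes
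\[H_a(N^p;H_b(Z;B'(N)))[a+b],\qquad a+b\geq1.\]
These functors have degree $\leq r+a$. The remaining piece $B^0/F(N)$ has degree $\leq r-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmU}]
We follow the proof of Theorem~\ref{ThmGL}, with $I(M)$ in place of $K(M)$ and with $d\leq g-u-m$. Lemmas~\ref{LemParity} and~\ref{LemSwap} hold with the same proofs, since $-1$ and the interchange of two copies of $H$ are isometries. By Theorem~\ref{ThmIU}, the spectral sequence of Step~1 converges to zero in total degrees $\leq g-u$. Step~2 is not needed.

By Lemma~\ref{LemDual} and (C), the group $U(M)$ acts transitively on the ordered simplices with $p\leq g-u$ vertices. The only other case in Step~3 is $p=g-u+1$ and $q=0$, where transitivity of $U(M\oplus H)$ suffices. In Step~4, Lemma~\ref{LemPiecesU} and induction give $D_j(N;Q)=0$ for $j\leq g-p-u+1-m$, hence for $j\leq q$, and $D_j(N;F)=0$ for $j<q$. The rest is unchanged.
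\end{proof}

\section{Homological Stability for Moduli Spaces of Manifolds}

Diffeomorphism groups have no central element $-1$, and their stabilisers have no unipotent part. We replace the former by a reflection of each handle and the latter by a space of embedded discs. Throughout, $2n\geq6$.

\subsection{Coefficient Systems on Manifolds}

Let $\calE$ be the topological category of compact connected $2n$-manifolds with a marked half-disc $D$ at the boundary, and of embeddings which are the identity on~$D$. Let $G(N)\simeq\Diff_\partial(N)$ be the group of diffeomorphisms which are the identity near $\partial N\cup D$. Extension by the identity makes $G$ a functor. We form boundary connected sums inside the marked half-discs, so that $N\natural L$ and the morphism $N\to N\natural L$ are natural. We do not distinguish isotopy equivalent objects such as $N$ and $N\natural D$.

We replace spaces by their singular simplicial sets. A \emph{coefficient system} is a simplicial functor $F$ from $\calE$ to simplicial $\kk$-modules. Let $X_F(N)=F(N)_{hG(N)}$ be the homotopy orbits, and let $D_*(N;F)$ be the homology of the cone of $X_F(N)\to X_F(N\natural W_{1,1})$. We write $F_L=F(-\natural L)$.

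We use the following model of $W_{1,1}$. Give $S^n\times S^n$ the coordinates $(x_0,\dots,x_n,y_0,\dots,y_n)$ and remove a small ball around the point $x_0=y_0=1$. Changing the signs of $x_1$ and $y_1$ is a rotation near this ball. Undoing the rotation in a collar gives $\iota\in G(W_{1,1})$. It preserves the three copies
\[T=\{y_n\leq0\},\qquad T'=\{x_n\leq0\},\qquad T_+=\{y_n\geq0\}\]
of $S^n\times D^n$. We place $D$ in the disc $T\cap T'$. Thus $W_{1,1}$ is a disc with two $n$-handles, and $T$ and $T'$ each contain one of them. We write $T^p$ for the boundary connected sum of $p$ copies of~$T$.

\begin{defn}
Choose $r\geq0$ of the $a+2b$ displayed $n$-handles of a manifold $N'\natural T^a\natural W_{b,1}$. For $J\subseteq\{1,\dots,r\}$ let $N^J$ be obtained by omitting the chosen handles not in~$J$. We call $J\mapsto N^J$ a \emph{handle cube}. A coefficient system has \emph{order}~$w$ if its total cofibre on every handle cube of dimension $r\geq0$ has no homology in degrees below $\lfloor(w+r)/2\rfloor$.
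\end{defn}

The constant system $\kk$ has order~$0$, so the following theorem implies Theorem~C.

\begin{thm}\label{ThmMfd}
Let $u=\usr(\Z[\pi_1(W)])$ and let $F$ have order $2m$. Then $D_d(W;F)=0$ for $d\leq g(W)-u-1+m$.
\end{thm}

Suppose that $F$ has order~$w$. By adding one handle at a time, the cones of $F\to F_{T^p}$ and $F_{T^p}\to F_{W_{p,1}}$ have order $w+1$. In the same way, the total cofibre of the square formed by $F$, $F_{T^p}$, $F_{T'^p}$ and $F_{W_{p,1}}$ has order $w+2$.

There is a second way to raise the order. We regard $T^p$ as the complement in $D$ of tubular neighbourhoods of $p$ standard $(n-1)$-discs. This gives homomorphisms
\[G(N)\longrightarrow P(N):=G(N\natural T^p)\subseteq G(N\natural D)\]
whose composite is an equivalence. Let $A$ be a coefficient system for which the action of $G(N)$ on $A(N)$ is naturally extended to $P(N)$. Examples are $F_{T^p}$, $F_{W_{p,1}}$ and the cone of the map between them. Put
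\[(\Ind A)(N)=\kk[G(N\natural D)]\otimes_{P(N)}A(N).\]
This is a coefficient system, and Shapiro's lemma gives a natural equivalence
\begin{equation}\label{EqShapiro}
X_{\Ind A}(N)\simeq A(N)_{hP(N)}.
\end{equation}

\begin{lem}\label{LemInd}
If $A$ has order $w$, then the cone of $A\to\Ind A$ has order $w+1$.
\end{lem}

\begin{proof}
The space $E(N)=G(N\natural D)/P(N)$ is connected. By isotopy extension it is equivalent to the standard component of the space of normally framed embeddings of $p$ discs $D^{n-1}$ in $N\natural D$, fixed on the boundary. The module $(\Ind A)(N)$ is the complex of chains on $E(N)$ with twisted coefficients $A(N)$.

Fix a handle cube of dimension $r$. We first show that for non-empty $S\subseteq\{1,\dots,r\}$ the map
\begin{equation}\label{EqDisj}
\operatorname*{hocolim}_{I\subsetneq S}E(N^I)\longrightarrow E(N^S)
\end{equation}
is $(|S|-1)$-connected. For $j\in S$ let $O_j\subseteq E(N^S)$ be the open set of embeddings which miss the cocore of the $j$-th handle. Then $\bigcap_{j\in S\setminus I}O_j$ is equivalent to a union of components of the space of framed embeddings in $N^I\natural D$.

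Only the standard component occurs. Indeed, by general position and Smale--Hirsch theory, components are distinguished by elements of $\pi_{n-1}(\Fr(N^I))^p$, where $\Fr$ is the frame bundle. As $T$ and $W_{1,1}$ are parallelisable, the retraction $N^S\simeq N^I\vee\bigvee S^n\to N^I$ lifts to frame bundles, so these groups inject into those for~$N^S$.

Thus \eqref{EqDisj} is equivalent to the inclusion of $\bigcup_jO_j$. The cocores are disjoint $n$-discs, and for an $(n-1)$-disc it is a condition of codimension one to meet one of them. By multitransversality, no member of a generic family with fewer than $|S|$ parameters meets all of them. This proves the statement about~\eqref{EqDisj}.

For $I\subseteq J$ let $Q(I,J)$ be the chains on $E(N^I)$, relative to the basepoint, with coefficients in $A(N^J)$. We must estimate the total cofibre of $J\mapsto Q(J,J)$. Factor each edge of this cube by first enlarging the second variable and then the first. This cuts the cube into $2^r$ cubes, one for each~$S$, consisting of the pairs with $I\subseteq S\subseteq J$.

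In the cube belonging to $S$, first take the total cofibre in~$J$. This gives twisted coefficients on $E(N^S)$ with no homology below degree $\lfloor(w+r-|S|)/2\rfloor$. If $S\neq\emptyset$, taking the total cofibre in $I$ raises this bound by $|S|$, by~\eqref{EqDisj}. If $S=\emptyset$, the bound rises by~$1$ because $E(N^\emptyset)$ is connected. In either case the result is at least $\lfloor(w+r+1)/2\rfloor$.
\end{proof}

The next lemma takes the place of Lemma~\ref{LemParity}.

\begin{lem}\label{LemSign}
Let $A$ be an isotopy invariant functor from $\calE$ to abelian groups. Suppose that for each $p\geq1$ the group $A(T^p)$ is generated by the images of $A(T)$ under the inclusions of the summands. Then applying $\iota$ in every summand acts as $-1$ on the cokernel $\overline A(T^p)$ of $A(D)\to A(T^p)$.
\end{lem}

\begin{proof}
It suffices to treat $p=1$. The manifold $T$ is the product of $D^{n-1}$ and a sphere $S^{n+1}=\R^{n+1}\cup\{\infty\}$ with two round holes, marked over~$\infty$. The space of ordered pairs of holes in $\R^{n+1}$ is simply-connected. So moving the holes identifies any two such models, uniquely up to isotopy. The map $\iota$ interchanges the two holes by a rotation.

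Let $Y$ be the same product with three holes $0,1,2$. Let $p_j\colon Y\to Y_j$ fill in the hole~$j$. For $\{j,k,l\}=\{0,1,2\}$ let $e_{kl}\colon T\to Y_j$ be the identification given by the ordered pair $(k,l)$, so that $e_{lk}\simeq e_{kl}\iota$. Let $i_k\colon T\to Y$ be the embedding whose first hole is $k$ and whose second hole is a ball containing the other two. Then $p_ji_k\simeq e_{kl}$, while $p_ki_k$ factors through a disc.

The maps $i_1$ and $i_2$ identify $Y$ with $T^2$, so their images generate $\overline A(Y)$. Hence $(p_1,p_2)$ is injective on $\overline A(Y)$. By applying $p_1$ and $p_2$ we see that $i_0\iota x=i_1x+i_2x$ for all $x\in\overline A(T)$. Applying $p_0$ now gives $0=e_{12}(x+\iota x)$.
\end{proof}

\subsection{The Complex and its Connectivity}

Let $g\leq g(W)$ and $u=\usr(\Z[\pi_1(W)])$. Let $\calI(W)$ be the module of regular homotopy classes of immersed $n$-spheres in $W$ with trivial normal bundle and a path to the basepoint. With Wall's intersection and self-intersection forms it is a quadratic module over $\Z[\pi_1(W)]$ of Witt index at least~$g$ \cite[Sec.~4.1]{Fri}. We use the Whitney trick in the following form \cite[Ch.~5]{Wall}. A class with $\mu=0$ contains an embedding, and intersection points which cancel in $\Z[\pi_1(W)]$ can be removed.

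Fix an open disc $O\cong\R^{2n-1}$ in $\partial W$, next to $D$ and disjoint from it. The \emph{foot} of $T$ is the flat face of its marked half-disc. The \emph{core} of $T$ is the sphere $S^n\times\{0\}$ together with a radial arc to the foot. We consider embeddings $T\to W\setminus D$ which send the foot into $O$ by a translation and scaling, and the rest into the interior. Each of them determines a class in $\calI(W)$.

Let $K_p(W)$ be the space of ordered $p$-tuples of such embeddings with disjoint images and $\lambda$-unimodular classes. Omitting entries makes these spaces a semisimplicial space, augmented over the point $K_0(W)$. The following proof adapts \cite[Sec.~5]{GRW} and \cite[Sec.~4.2]{Fri}, with Theorem~\ref{ThmIU} as its input.

\begin{prop}\label{PropKW}
The realisation of $K_\bullet(W)$ is $(g-u-2)$-connected. For $p\leq g-u-1$ the group $G(W)$ acts transitively on $\pi_0K_p(W)$.
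\end{prop}

\begin{proof}
Define $K'_p(W)$ by requiring only the cores to be disjoint. Shrinking towards the cores shows that $K_p(W)\to K'_p(W)$ is a weak equivalence. Let $K^\delta$ be the discrete simplicial complex of unordered such tuples. It maps to $I(\calI(W))$.

Let $k\leq g-u-2$ and let $f\colon\partial I^{k+1}\to K^\delta$ be simplicial for a PL triangulation. By Theorem~\ref{ThmIU} and \cite[Thm.~2.4]{GRW}, its image in $I(\calI(W))$ has a simplicial nullhomotopy with the following properties. The star of each interior vertex meets the boundary in a single, possibly empty, simplex. No edge with an interior vertex is collapsed.

We lift the interior vertices one at a time. Represent the class of the next vertex by an embedded sphere transverse to all earlier cores. Its intersection number with each adjacent earlier core is zero, so Whitney moves make it disjoint from those cores. Since $n\geq3$, the Whitney discs can be chosen to miss all other cores. Choose a normal framing, and an arc to $O$ in the prescribed homotopy class which misses the earlier cores. This lifts the vertex. By the two properties above, these lifts give a nullhomotopy of~$f$. So $K^\delta$ is $(g-u-2)$-connected. The same argument, avoiding $p$ further cores, shows that the link of a simplex with $p$ vertices is $(g-u-p-2)$-connected. By \cite[Prop.~2.14]{RWW} these bounds also hold for the ordered versions.

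To restore the topology, let $B_{p,q}\subseteq K'_p(W)\times K'_q(W)^\delta$, for $p,q\geq1$, be the open set of pairs whose concatenation is a simplex. Here $\delta$ denotes the discrete topology. The map $|B_{p,\bullet}|\to K'_p(W)$ is a Serre microfibration whose fibres are ordered links. So it is $(g-u-p-1)$-connected, and $|B_{\bullet,\bullet}|\to|K'_\bullet(W)|$ is $(g-u-2)$-connected \cite[Sec.~2.2, 2.3]{GRW}. By the straight line homotopy this map factors up to homotopy through the $(g-u-2)$-connected space $|K'_\bullet(W)^\delta|$. This proves the first claim.

For transitivity let first $p=1$ and $g\geq u+2$, so that $K^\delta$ is connected. By Lemma~\ref{LemDual} the classes of an edge have a dual. The Whitney trick realises the dual by disjoint framed spheres, each meeting its own core once and missing the other core. So the two vertices extend to disjoint copies of $W_{1,1}$ attached to the boundary, and an element of $G(W)$ interchanges these up to isotopy.

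For $p>1$ we may therefore assume that the first entry is $T_+$ in a fixed decomposition $W=N\natural W_{1,1}$ with $g(N)\geq g-1$. Its complement $N\natural T$ has the same fundamental group as~$W$. The other entries are $\lambda$-unimodular in $\calI(N\natural T)$, because a class orthogonal to the first entry can be pushed off it. Move their feet into a smaller disc and use induction.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmMfd}}

We show by induction on $g$, for all $F$ at once, that $D_d(W;F)=0$ if $g(W)\geq g$ and $d\leq g-u-1+m$. The values of $F$ have no homology below degree~$m$, so we may assume $d\geq m$. Put $W'=W\natural W_{1,1}$.

\emph{Step 1: The spectral sequence.} Let $Z_p$ be the cone of
\[(\kk[K_p(W)]\otimes F(W))_{hG(W)}\longrightarrow(\kk[K_p(W')]\otimes F(W'))_{hG(W')}.\]
By Proposition~\ref{PropKW} the total complex of $Z_\bullet$ has no homology in degrees $\leq g-u+m$. It maps to the total complex of the alternating quotients $Z_p\otimes_{\Sigma_p}\mathrm{sgn}$. So $H_d(Z_0)$ maps to zero in the homology of the latter complex. In the spectral sequence of that complex we thus have
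\[E^1_{0,d}=D_d(W;F),\qquad E^\infty_{0,d}=0.\]
Precomposing all embeddings with $\iota$ gives an endomorphism $\iota^*$ of this spectral sequence which is the identity for $p=0$.

Let $p\geq1$ and $q=d+1-p$. We must show that the differential from $E^p_{p,q}$ to $E^p_{0,d}$ vanishes. We may assume $q\geq m$, so $p\leq g-u$. Write $W=N\natural W_{p,1}$, where $g(N)\geq g-p$ and $W_{p,1}$ meets the boundary in a disc in~$O$. The induction hypothesis gives
\begin{equation}\label{EqInd}
\begin{aligned}
D_j(N;F')&=0\quad\text{for $j<q$, if $F'$ has order $2m$,}\\
D_j(N;F')&=0\quad\text{for $j\leq q$, if $F'$ has order $2m+2$.}
\end{aligned}
\end{equation}

\emph{Step 2: The standard simplex.} The $p$ copies of $T_+$ in $W_{p,1}$ give a point $\phi\in K_p(W)$ with complement $N\natural T^p$. Its stabiliser is equivalent to $P(N)$, so \eqref{EqShapiro} gives a map
\[Y_j:=D_j(N;\Ind F_{W_{p,1}})\longrightarrow H_j(Z_p).\]
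By Lemma~\ref{LemInd} and \eqref{EqInd} we have $Y_j=0$ for $j<q$. We claim that $H_j(Z_p)=0$ for $j<q$ and that $Y_q\to H_q(Z_p)$ is surjective.

Recording the feet is a $G(W)$-invariant fibration from $K_p(W)$ to a space of configurations of discs in~$O$, which is simply-connected. If $p\leq g-u-1$, then Proposition~\ref{PropKW} and isotopy extension identify the homotopy orbits of the fibre with $BP(N)$. The same holds for~$W'$, and the claim follows from the relative Serre spectral sequence. If $p=g-u$ then $q=m$. In this case $Z_p$ has no homology below degree $m$, and $H_m(Z_p)$ is a quotient of the absolute group for~$W'$. The argument still applies to $W'$, which proves the claim.

As $\Sigma_p$ acts freely on $K_p$, we conclude that $E^1_{p,q}=(H_q(Z_p)\otimes\mathrm{sgn})_{\Sigma_p}$.

\emph{Step 3: The action of $\iota$.} Let $h\in G(W_{p,1})$ be $\iota$ in every summand. It normalises $P(N)$ and so acts on~$Y_q$. We claim that it acts as $-1$ modulo the image of $D_q(N;F)$. Consider the diagram
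\[\begin{array}{ccccc}
F&\longrightarrow&F_{T^p}&\longrightarrow&\Ind F_{T^p}\\
\downarrow&&\downarrow&&\downarrow\\
F_{T'^p}&\longrightarrow&F_{W_{p,1}}&\longrightarrow&\Ind F_{W_{p,1}}.
\end{array}\]
The total cofibre of the left square has order $2m+2$. So does that of the right square, by Lemma~\ref{LemInd} applied to the cone of the middle vertical map. Define functors on $\calE$ by
\[A(L)=D_q(N\natural L;F),\qquad A'(L)=D_q(N;F_L).\]
By \eqref{EqShapiro}, \eqref{EqInd} and the Mayer--Vietoris sequence, the map $A(T^p)\oplus A'(T'^p)\to Y_q$ is surjective. It is equivariant for~$h$. So it suffices to check that $A$ and $A'$ satisfy the hypothesis of Lemma~\ref{LemSign}.

Consider a cube $J\mapsto T^J$ of dimension $j\geq2$. The total cofibre of $J\mapsto F_{T^J}$ has order $2m+j$ by definition. Next let $\Psi F$ be the cone of $F\to\Ind F_T$, formed with a single disc. By Lemma~\ref{LemInd} the operation $\Psi$ raises the order by one. By \eqref{EqShapiro} the cone of $X_F(N)\to X_F(N\natural T)$ is $X_{\Psi F}(N)$, naturally in~$N$. So the total cofibre of $J\mapsto X_F(N\natural T^J)$ is $X_{\Psi^jF}(N)$, where $\Psi^jF$ has order $2m+j$.

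By \eqref{EqInd}, neither kind of total cofibre contributes to $D_q$. Thus, for both $A$ and $A'$, the value on any $T^k$ is a quotient of the $q$-th homology of the homotopy pushout of the terms for its $k$ summands, taken under the term for~$D$. As $D_{q-1}(N;F)=0$, this group is generated by the $k$ summands. This proves the claim.

We have $h\phi=\phi\iota$, and elements of $G(W)$ act trivially on the homology of~$Z_p$. So under $Y_q\to H_q(Z_p)$ the action of $h^{-1}$ corresponds to~$\iota^*$. Hence $\iota^*$ acts as $-1$ on $H_q(Z_p)$ modulo the image of $D_q(N;F)$.

\emph{Step 4: The differentials.} Let $p\geq2$. A permutation of the entries of $\phi$ is realised by an element of $G(W_{p,1})$ followed by an isotopy inside $W_{p,1}$. Such an element centralises $G(N\natural W_{1,1})$ and fixes the image of $F(N\natural W_{1,1})$. So $\Sigma_p$ fixes the image of $D_q(N;F)$ in $H_q(Z_p)$ pointwise, and this image vanishes in $E^1_{p,q}$. By Step~3, $\iota^*$ acts as $-1$ on $E^1_{p,q}$. It acts as $1$ on $E^1_{0,d}$, so the differential is zero.

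For $p=1$ the same argument applies once we know that $d^1$ vanishes on the image of $D_d(N;F)$. This says that $D_d(N;F)\to D_d(W;F)$ is zero. Regard $W_{2,1}$ as a disc with copies of $S^n\times S^n$ attached by connected sum at two points. Interchanging the points, with constant framings, gives $\tau\in G(W_{2,1})$ which interchanges the summands. The space of unordered pairs of points in $D^{2n}$ has fundamental group $\Z/2$, so $[\tau]=0$ in $H_1(BG(W_{2,1});\kk)$. As in Lemma~\ref{LemSwap}, the map in question factors through the boundary map to $H_{d-1}(X_F(N))$ followed by the product with~$[\tau]$. It is therefore zero.

All differentials into $E_{0,d}$ vanish, so $D_d(W;F)=E^\infty_{0,d}=0$.\qed

\end{document}
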